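\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{Stable rationality of $\mathcal{A}_5$}
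\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli space $\cA_5$ of complex principally polarized abelian fivefolds is birational to the quotient of the Lagrangian Grassmannian $\LG(5,10)$ by the Weyl group $W(E_6)$, acting through its irreducible representation of dimension $10$. It follows that $\cA_5\times\PP^4$ is rational. We also prove that the Prym moduli spaces $\cR_5$ and $\cR_6$ are rational.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

It is an old question whether the moduli of abelian varieties can be described by free parameters. The moduli space $\cA_g$ of principally polarized abelian varieties of dimension $g$ is rational for $g\leq 3$, by the work of Igusa~\cite{igusa} and Katsylo~\cite{katsylo}, and it is of general type for $g\geq 7$~\cite{mumford}. In the early 1980s, Clemens~\cite{clemens} proved that $\cA_4$ is unirational, and Donagi~\cite{donagi84}, Mori and Mukai~\cite{morimukai} and Verra~\cite{verra84} did the same for $\cA_5$.
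\medskip

Our motivation is to go beyond unirationality for $\cA_5$. To the best of our knowledge, its stable rationality was open. The usual parametrizations pass through the moduli space $\cR_g$ of connected \'etale double covers of curves of genus $g$, for $g=6$. They stop at unirationality because the Prym map $\cR_6\to\cA_5$ has degree $27$. The space $\cR_g$ itself was known to be rational for $g\leq 4$ and unirational for $g=5,6$ (see the survey~\cite[Section~4]{verrasurvey}).
\medskip

Our construction resembles Bouchet's classification of curves of genus $4$~\cite{bouchet}. There the curve is placed on the quadric that it determines, and is written in terms of the two pencils of that surface. Isomorphism classes then become orbits of a group made of one $\SL_2$ for each pencil and of the exchange of the pencils. We give a similar description of a curve of genus $6$ \emph{together with a double cover}. The surface is the quintic del Pezzo surface, as in Shepherd-Barron's work on $\cM_6$~\cite{sb}, and it has five pencils of conics. Their direct sum is a symplectic space of dimension $10$, and the double cover is encoded by a Lagrangian subspace of it.
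\medskip

The closest earlier work is that of Farkas and Verra~\cite{fv}, who dominate $\cR_6$ by a linear system of four-nodal threefolds of bidegree $(2,2)$ in $\PP^2\times\PP^2$. The symmetries of the ambient fourfold are studied in~\cite{cks}, and the comparison of the two conic bundle structures of a threefold of bidegree $(2,2)$ is an idea of Verra~\cite{verra04}. For Lagrangian degeneracy loci in general, see~\cite{epw}. The new point is that an affine part of the system of Farkas and Verra is a cell of our Lagrangian Grassmannian. On the Grassmannian, the deck transformations over $\cR_6$ and the exchange of the two planes are all biregular, and they generate $W(E_6)$.
\medskip

Section~\ref{sec:geometry} reduces the problem to finding one extra symmetry, and Section~\ref{sec:tools} gathers some standard facts. Section~\ref{sec:six} treats genus $6$ and contains the results on $\cA_5$. Section~\ref{sec:five} treats genus $5$.
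\bigskip

We fix some notation. We work over $\CC$, and all moduli spaces are coarse. We write $X\sim Y$ when $X$ and $Y$ are birational. If a group $\Gamma$ acts on an irreducible variety $X$,\linebreak[1] then $X/\Gamma$ is any variety with function field $\CC(X)^\Gamma$. For a symplectic space $V$, we denote by $\LG(V)$ the variety of its Lagrangian subspaces and by $\GSp(V)$ its group of similitudes. The elements of $\GSp(V)$ acting trivially on $\LG(V)$ are the scalars.
\medskip

Our results are the following.

\begin{theorem*}[see Theorem~\ref{thm:main}]
The irreducible representation $V$ of $W(E_6)$ of dimension $10$ has a symplectic form which is invariant up to sign, and
\[\cA_5\sim \LG(V)/W(E_6)\,,\qquad \cR_6\sim\LG(V)/W(D_5)\,.\]
The Prym map is the natural projection.
\end{theorem*}

\begin{cor*}[see Corollary~\ref{cor:stable}]
The variety $\cA_5\times\PP^4$ is rational. In particular, $\cA_5$ is stably rational.
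\end{cor*}

\begin{theorem*}[see Theorems~\ref{thm:R6} and~\ref{thm:R5}]
The varieties $\cR_5$ and $\cR_6$ are rational.
\end{theorem*}

We do not decide whether $\cA_5$ itself is rational.

\section{Geometry of the problem}\label{sec:geometry}

A point of $\cR_g$ is a pair $(C,\eta)$, where $C$ is a smooth connected projective curve of genus $g$ and $\eta\in\mathrm{Pic}(C)$ has order exactly $2$. The variety $\cR_g$ is irreducible, and for $g\geq3$ it is finite of degree $2^{2g}-1$ over $\cM_g$. We denote by $P(C,\eta)\in\cA_{g-1}$ the Prym variety.

\begin{theorem}[\cite{ds}, \protect{\cite[Theorem 4.2]{donagi92}}]\label{thm:donagi}
The map $P:\cR_6\to\cA_5$ is dominant and generically finite of degree $27$. Its monodromy group is $W(E_6)$, acting as on the $27$ lines of a cubic surface.
\end{theorem}

The group $W(E_6)$ has order $27\cdot 1920$, and its action on the $27$ lines is primitive. This gives a way to recognize $\cA_5$ as a quotient.

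\begin{prop}\label{prop:criterion}
Let $H$ be a group of order $1920$ of automorphisms of an irreducible variety $X$, and let $\rho:X\dashrightarrow\cR_6$ be a rational map which induces $X/H\sim\cR_6$. Let $\tau\notin H$ be an automorphism of $X$ such that $P\circ\rho\circ\tau=P\circ\rho$. Then $G=\langle H,\tau\rangle$ is isomorphic to $W(E_6)$, and $P\circ\rho$ induces $X/G\sim\cA_5$.
\end{prop}

\begin{proof}
The group $G$ acts faithfully on $\CC(X)$ and fixes the subfield $\CC(\cA_5)$, over which $\CC(X)$ is finite. Hence $G$ is finite, and
\[\CC(\cA_5)\subset \CC(X)^G\subsetneq \CC(X)^H=\CC(\cR_6)\,.\]
By primitivity, no field lies strictly between $\CC(\cA_5)$ and $\CC(\cR_6)$. So $\CC(X)^G=\CC(\cA_5)$ and $|G|=27\cdot1920$. The Galois extension $\CC(X)/\CC(\cA_5)$ contains the Galois closure of $\CC(\cR_6)$. Thus $G$ surjects onto $W(E_6)$, which has the same order.
\end{proof}

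We will build $X$ from the quintic del Pezzo surface. Let $U=\CC^3$ and
\[u_1=(1,1,1),\quad u_2=(1,-1,-1),\quad u_3=(-1,1,-1),\quad u_4=(-1,-1,1)\,,\]
so that $\sum u_i=0$. Let $S$ be the blow-up of $\PP(U)$ at these four points. Let $h$ be the class of a line, and let $e_i$ be the exceptional classes. The five pencils of conics of $S$ have classes
\[D_i=h-e_i\quad(1\leq i\leq4),\qquad D_5=2h-e_1-e_2-e_3-e_4\,.\]
We have $\sum D_i=-2K_S$ and $\dim|-2K_S|=15$. The group $\mathrm{Aut}(S)=\fS_5$ permutes the $D_i$ in the natural way. The stabilizer of $D_5$ is the group $\fS_4\subset\mathrm{GL}(U)$ which permutes the $u_i$.

\begin{theorem}[\cite{sb}]\label{thm:sb}
The natural map $|-2K_S|/\fS_5\dashrightarrow\cM_6$ is birational.
\end{theorem}

\section{Preliminaries}\label{sec:tools}

\subsection{Quotients of vector bundles}

We use the no-name lemma in the following form.

\begin{lemma}\label{lem:noname}
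Let $\Gamma$ be a finite group acting faithfully on an irreducible variety $X$, and let $E$ be a $\Gamma$-linearized vector bundle of rank $r$ on $X$. Then
\[E/\Gamma\sim X/\Gamma\times\PP^r\,,\qquad \PP(E)/\Gamma\sim X/\Gamma\times\PP^{r-1}\,.\]
If $r=2n$ and $E$ has a symplectic form which $\Gamma$ multiplies by a character, then $\LG(E)/\Gamma\sim X/\Gamma\times\PP^{n(n+1)/2}$.
\end{lemma}

\begin{proof}
Let $k=\CC(X)^\Gamma$. By Galois descent, the generic fibre of $E$ is $\CC(X)\otimes_kE_0$, where $E_0$ is the space of invariant rational sections. This gives the first two statements. By Hilbert's Theorem 90, a nonzero multiple of the symplectic form by a rational function is invariant, so it descends to $E_0$. Then $E_0$ has a symplectic basis, and $\LG(E_0)$ is rational over $k$.
\end{proof}

\subsection{Lagrangian subspaces and quadratic forms}\label{sec:lag}

Let $(V,\omega)$ be a symplectic space and let $B\in\LG(V)$. We identify $V/B$ with $B^*$ by $v\mapsto\omega(v,\cdot)$. Let $\Omega\subset\LG(V)$ be the open set of Lagrangian complements of $B$.

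\begin{definition}
For $\Lambda\in\Omega$, let $\Phi_\Lambda$ be the quadratic form on $V=\Lambda\oplus B$ given by $\Phi_\Lambda(\lambda+b)=\omega(\lambda,b)$.
\end{definition}

The choice of $\Lambda_0\in\Omega$ identifies $V$ with $B^*\oplus B$. The elements of $\Omega$ are then the graphs $\Lambda_q=\{(\xi,-q\xi)\}$, where $q\in\Sym^2B$ is seen as a symmetric map $B^*\to B$. We have
\begin{equation}\label{eq:affine}
\Phi_{\Lambda_q}(\xi,b)=\Phi_{\Lambda_0}(\xi,b)+q(\xi,\xi)\,.
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $L\in\LG(V)$, $\Lambda\in\Omega$ and $E=L/(L\cap B)$. Then $\Phi_\Lambda|_L$ descends to $E$. The associated map $E\to E^*=B/(L\cap B)$ is induced by the projection $L\to V/\Lambda= B$.
\end{lemma}

\begin{proof}
Since $L$ and $B$ are Lagrangian, $\omega$ gives a perfect pairing between $E$ and $B/(L\cap B)$. Let $v=\lambda+b$ and $v'=\lambda'+b'$ lie in $L$. From $\omega(v,v')=0$ we get $\omega(\lambda,b')=\omega(\lambda',b)$. So the polar form of $\Phi_\Lambda|_L$ is $(v,v')\mapsto\omega(\lambda',b)=\omega(v',b)$, which vanishes when $v'\in B$.
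\end{proof}

\subsection{Conic bundles}

Let $E$ be a vector bundle of rank $3$ on a smooth projective rational surface, with an $\cO$-valued quadratic form whose determinant defines a smooth connected curve $C$. The isotropic lines form a smooth threefold $Y\subset\PP(E)$. Along $C$ the form has rank $2$, and its kernel is a line bundle $\cK$. The components of the singular conics form the \'etale double cover of $C$ associated with $\eta=\det(E|_C/\cK)$.

\begin{theorem}[\cite{beauville,beltrametti}]\label{thm:conic}
If $\eta$ is not trivial, the intermediate Jacobian $JY$ is isomorphic to $P(C,\eta)$ as a principally polarized abelian variety.
\end{theorem}

\begin{theorem}[\protect{\cite[Section 3]{cg}}]\label{thm:cg}
Among smooth projective threefolds $Y$ with $h^{1,0}=h^{3,0}=0$, the product of the indecomposable principally polarized factors of $JY$ which are not Jacobians of curves is a birational invariant.
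\end{theorem}

\section{Case of genus $6$}\label{sec:six}

Let $A_i=H^0(S,\cO(D_i))$ and $V=A_1\oplus\dots\oplus A_5$. The torus $T=(\CC^\times)^5$ acts on $V$ by scaling the summands. For $i\leq4$, $A_i$ is the plane of linear forms on $U$ vanishing at $u_i$. We identify linear forms with vectors by the dot product, and we define an alternating form $\omega_i$ on $A_i$ by
\[\alpha\times\beta=\omega_i(\alpha,\beta)\,u_i\,.\]
The plane $A_5$ consists of the quadratic forms $\sum c_kx_k^2$ with $c_1+c_2+c_3=0$. On it we put $[c,c']=c_1c_2'-c_2c_1'$ and $\omega_5=-4[\cdot,\cdot]$. We endow $V$ with the symplectic form $\omega=\omega_1+\dots+\omega_5$.

For $p\in S$, let $L_{i,p}\subset A_i$ be the line of sections vanishing at $p$. The spaces $L_p=\bigoplus_iL_{i,p}$ are Lagrangian, and they form a subbundle
\[L\simeq\bigoplus_{i=1}^5\cO(-D_i)\subset V\otimes\cO_S\,.\]

We apply Proposition~\ref{prop:criterion} to $X=\LG(V)$ in three steps:
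\begin{enumerate}
\item we construct $H$ and $\rho$,
\item we identify a cell of $\LG(V)$ with a family of threefolds in $\PP^2\times\PP^2$,
\item we obtain $\tau$ by exchanging the two planes.
\end{enumerate}

\subsection{A distinguished Lagrangian subspace}

Let $B$ be the space of bilinear forms $b$ on $U$ such that $b(u_i,u_i)=0$ for $1\leq i\leq 4$. It has dimension $5$, and its elements are
\[b(x,y)=\sum_k c_kx_ky_k+\det(a,x,y),\qquad c\in A_5,\ a\in U\,.\]
We view $B$ as a subspace of $V$ through the injective map
\[b\longmapsto\big(b(\cdot,u_1),\dots,b(\cdot,u_4),\,c\big)\,.\]

\begin{lemma}\label{lem:B}
The subspace $B$ has the following properties.
\begin{enumerate}
\item It is Lagrangian, and $\sum\omega_i|_B=0$ is the only linear relation among the forms $\omega_i|_B$, up to a scalar.
\item For every $p\in S$, we have $\dim(L_p\cap B)=2$. If $p$ lies over a point $[x]\in\PP(U)$ other than the $[u_i]$, then $L_p\cap B=\{b\in B~|~b(x,\cdot)=0\}$.
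\item Its stabilizer in $\prod_i\SL(A_i)$ is $\{\pm\mathrm{id}_V\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $b(\cdot,u_i)=cu_i+u_i\times a$, where $cu_i$ is the coordinatewise product. Expanding the cross product gives, for $i\leq4$,
\[\omega_i(b,b')=[c,c']+cu_i\cdot a'-c'u_i\cdot a+\det(u_i,a,a')\,.\]
The last three terms are linear in $u_i$, so the sum over $i\leq 4$ is $4[c,c']$. Hence $B$ is Lagrangian. Assume that $\sum\mu_i\omega_i|_B=0$. Taking $c=c'=0$ gives $\sum_{i\leq4}\mu_iu_i=0$, so $\mu_1=\dots=\mu_4$. Then $(\mu_5-\mu_1)\omega_5|_B=0$, so $\mu_5=\mu_1$.

(2) Let $p$ be any point, with image $[x]\in\PP(U)$. We claim that $b\in L_p$ if and only if $b(x,\cdot)=0$ and $c\in L_{5,p}$. This is clear when $[x]$ is none of the $[u_i]$, since the $u_i$ span $U$. In that case the first condition implies the second. If $p$ is the direction $d$ at $u_1$, say, then $b\in L_p$ means that
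\[b(d,u_1)=0,\qquad b(u_1,u_i)=0\ \ (i=2,3,4),\qquad b(u_1,d)+b(d,u_1)=0\,.\]
The middle equations say that $b(u_1,\cdot)=0$, the last one says that $c\in L_{5,p}$, and together they imply the first one. This proves the claim.

The forms $b\in B$ with $c\in L_{5,p}$ make up a space of dimension $4$, and they satisfy $b(x,x)=0$. The map $b\mapsto b(x,\cdot)$ sends this space onto $x^\perp$, as it already does so for the alternating forms. Its kernel has dimension $2$.

(3) Let $g=(g_i)$ stabilize $B$. It preserves the space $B_0=\{c=0\}\simeq U$, and in $B_0$ it preserves the kernel $\{a\in\CC u_i\}$ of the projection to $A_i$, for $i\leq 4$. So $g$ acts on $B_0$ by a scalar $\mu$. These four projections are surjective, hence $g_1=\dots=g_4=\mu=\pm1$. Then $(g-\mu)B\subset B\cap A_5=0$. Since $B$ surjects onto $A_5$, we get $g_5=\mu$.
\end{proof}

\subsection{Reduction to an orbit problem}

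The group $\fS_4$ linearizes $\cO(D_5)$. It acts on $A_5$ by permuting the $c_k$, so this representation is irreducible and its determinant is $\sgn$. By induction from $\fS_4$ to $\fS_5$, we linearize $\bigoplus\cO(D_i)$ under $\fS_5$. We obtain an action of $\fS_5$ on $V$ which permutes the $A_i$ and satisfies $gL_p=L_{gp}$.

The representation $\bigoplus\bigwedge^2A_i^*$ is the product of $\sgn$ and the permutation representation. It therefore contains a form with five nonzero components which $\fS_5$ multiplies by $\sgn$. After conjugating the action by an element of $T$, we may assume that this form is $\omega$.

\begin{definition}
Let $M\subset T$ be the group of the $(t_i)\in\{\pm1\}^5$ with $\prod t_i=1$. We put $H=M\rtimes\fS_5\subset\GSp(V)$.
\end{definition}

The group $H$ is isomorphic to $W(D_5)$ and has order $1920$. It contains no scalar other than $1$, so it acts faithfully on $\LG(V)$.
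\medskip

For $\Lambda\in\LG(V)$, consider the map of bundles of rank $5$
\[\varphi_\Lambda:L\longrightarrow (V/\Lambda)\otimes\cO_S\,.\]
Its determinant is a section of $\cO(-2K_S)$. Let $C_\Lambda$ be its zero scheme, and put $N_\Lambda=\mathrm{coker}\,\varphi_\Lambda$ and $\eta_\Lambda=N_\Lambda\otimes\cO(K_S)$.

\begin{lemma}\label{lem:curve}
For general $\Lambda$, the pair $(C_\Lambda,\eta_\Lambda)$ is a point of $\cR_6$, and we have $H^0(N_\Lambda)=V/\Lambda$.
\end{lemma}

\begin{proof}
The scheme $C=C_\Lambda$ is the pull-back under $p\mapsto L_p$ of the divisor of Lagrangian subspaces which meet $\Lambda$. Locally, this divisor is defined by the determinant of a generic symmetric matrix. So it is smooth outside the locus of corank at least $2$, which has codimension $3$ in $\LG(V)$. By Kleiman's transversality theorem~\cite{kleiman} for $\mathrm{Sp}(V)$, if $\Lambda$ is general then $C$ is a smooth curve and $\varphi_\Lambda$ has rank $4$ along it. The curve $C$ is connected because it is ample. By adjunction, $K_C=\cO_C(-K_S)$ and $C$ has genus $6$.

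The kernel of $\varphi_\Lambda|_C$ is the line bundle $\cK$ with fibres $L_p\cap\Lambda$. The cokernel $N_\Lambda$ has fibres $V/(L_p+\Lambda)$, so $\omega$ identifies it with $\cK^{-1}$. Taking determinants in
\[0\to\cK\to L|_C\to(V/\Lambda)\otimes\cO_C\to N_\Lambda\to0\]
gives $N_\Lambda^2\simeq\cO_C(-2K_S)$. Hence $\eta_\Lambda^2$ is trivial.

Each $\cO(-D_i)$ is the pull-back of $\cO_{\PP^1}(-1)$ by a conic fibration, so $L$ has no cohomology. Therefore $H^0(N_\Lambda)=V/\Lambda$. This space has dimension $5$, while $h^0(K_C)=6$. So $\eta_\Lambda$ is not trivial.
\end{proof}

\begin{prop}\label{prop:R6}
The map $\rho:\Lambda\mapsto(C_\Lambda,\eta_\Lambda)$ induces $\LG(V)/H\sim\cR_6$.
\end{prop}

\begin{proof}
The map $\rho$ is $H$-invariant because $H$ preserves $L$. We work on the $H$-stable open set where Lemma~\ref{lem:curve} holds and where the forms $\omega_i|_\Lambda$ span a space of dimension $4$. It is not empty, by Lemma~\ref{lem:B}~(1).

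Assume that $C_\Lambda=C_{\Lambda'}$ as curves in $S$, and that $\eta_\Lambda\simeq\eta_{\Lambda'}$. An isomorphism $N_\Lambda\to N_{\Lambda'}$ induces an isomorphism $\psi:V/\Lambda\to V/\Lambda'$ on global sections. On the kernels of the evaluation maps, it induces an automorphism $t$ of $L$ such that $\psi\circ\varphi_\Lambda=\varphi_{\Lambda'}\circ t$. For $i\neq j$, the class $D_i-D_j$ is nonzero and has anticanonical degree $0$, so it is not effective. Hence $t\in T$. Since the $L_p$ span $V$, the map $\psi$ is induced by $t$, and $\Lambda'=t\Lambda$.

As $\Lambda'$ is Lagrangian, $\sum t_i^2\omega_i$ vanishes on $\Lambda$. So all the $t_i^2$ are equal, and $t\in\CC^\times M$ because $5$ is odd. Thus $\Lambda'\in M\Lambda$.

In particular, the map $\Lambda\mapsto C_\Lambda\in|-2K_S|$ is generically finite. Its source and target have dimension $15$, so it is dominant, and so is $\rho$ by Theorem~\ref{thm:sb}. A general curve of genus $6$ has no nontrivial automorphism. By the same theorem, an isomorphism between general members of $|-2K_S|$ is therefore the restriction of an element of $\fS_5$. It follows that on a dense open set the fibres of $\rho$ are the orbits of $H$.
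\end{proof}

\subsection{Interlude: four-nodal threefolds of bidegree $(2,2)$}

Let $\cQ$ be the space of forms $F(x,y)$ of bidegree $(2,2)$ on $U\times U$ which are singular at the four points $(u_i,u_i)$. This is the linear system of~\cite{fv}. The product of two elements of $B$ lies in $\cQ$.

\begin{lemma}\label{lem:Q}
The multiplication map $\Sym^2B\to\cQ$ is injective, and its image is a hyperplane.
\end{lemma}

\begin{proof}
In this proof, we take $u_1,u_2,u_3$ as a basis of $U$. Let $B'$ be the span of the six monomials $x_iy_j$ with $i\neq j$. Their $21$ products are distinct monomials. A form of bidegree $(2,2)$ is singular at the first three points exactly when it does not involve the $15$ monomials $x_i^2y_i^2$, $x_i^2y_iy_j$ and $x_ix_jy_i^2$. Since $36-15=21$, the space of these forms is $\Sym^2B'$.

Write $B'=B\oplus\CC z$. Consider a form $q+zb+\mu z^2$, with $q\in\Sym^2B$, $b\in B$ and $\mu\in\CC$. It is singular at $(u_4,u_4)$ if and only if $\mu=0$ and $b(u_4,\cdot)=b(\cdot,u_4)=0$. Such a form $b$ descends to the plane $U/\CC u_4$ and has three isotropic lines there, so it is alternating. Hence $\cQ=\Sym^2B\oplus\CC\, z\det(u_4,x,y)$.
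\end{proof}

We now use the notation of Section~\ref{sec:lag} for our subspace $B$. By Lemma~\ref{lem:B}~(2), the quotient $E=L/(L\cap B)$ is a vector bundle of rank $3$ on $S$. For $\Lambda\in\Omega$, let $Y_\Lambda\subset\PP(E)$ be the zero scheme of $\Phi_\Lambda$.

\begin{lemma}\label{lem:IJ}
For general $\Lambda$, the scheme $Y_\Lambda$ is a smooth conic bundle with discriminant $C_\Lambda$, and $JY_\Lambda\simeq P(C_\Lambda,\eta_\Lambda)$.
\end{lemma}

\begin{proof}
If we identify $V/\Lambda$ with $B$, then $\varphi_\Lambda$ is the identity on the subbundle $L\cap B$. By Lemma~\ref{lem:reduction}, the map $E\to E^*$ has the same determinant and the same cokernel as $\varphi_\Lambda$. So the discriminant is $C_\Lambda$, and along it the kernel of the form is $N_\Lambda^{-1}$. We also get $(\det E)^{2}\simeq\cO(2K_S)$, hence $\det E\simeq\cO(K_S)$ since $\mathrm{Pic}(S)$ has no torsion. The double cover of $C_\Lambda$ is therefore associated with $\det E\otimes N_\Lambda=\eta_\Lambda$, and Theorem~\ref{thm:conic} applies.
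\end{proof}

\begin{prop}\label{prop:cell}
Fix $\Lambda_0\in\Omega$. There exists $F_0\in\cQ\smallsetminus\Sym^2B$ such that, for general $q\in\Sym^2B$, the threefold $Y_{\Lambda_q}$ is birational to the hypersurface $\{F_0+q=0\}$ of $\PP(U)\times\PP(U)$.
\end{prop}

\begin{proof}
For $x\in U$ and $s\in\CC^4$, put
\[v(x,s)=(s_1\,x\times u_1,\ \dots,\ s_4\,x\times u_4,\ 0)\in V\,,\qquad y=\sum s_iu_i\,.\]
For $\beta\in A_i$ we have $(x\times u_i)\times\beta=\beta(x)u_i$. Hence
\begin{equation}\label{eq:pairing}
\omega(v(x,s),b)=\sum s_i\,b(x,u_i)=b(x,y)\qquad\text{for all }b\in B\,.
\end{equation}
Assume that $[x]$ is none of the $[u_i]$, and view it as a point of $S$. Then $v(x,s)\in L_x$. By Equation~\eqref{eq:pairing}, its class in $E_x\subset B^*$ is the evaluation at $(x,y)$. The map $b\mapsto b(x,\cdot)$ from $B$ to $U^*$ is surjective, since its kernel has dimension $2$. So sending $y$ to the class of $v(x,s)$ is an isomorphism $U\to E_x$.

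It follows that $F_\Lambda(x,y)=\Phi_\Lambda(v(x,s))$ does not depend on the choice of $s$, and that it is an equation of $Y_\Lambda$ outside the exceptional curves. Choosing $s$ as a linear function of $y$, we see that $F_\Lambda$ is a form of bidegree $(2,2)$. For a given $i$, we can choose this linear function so that it sends $u_i$ to the $i$-th basis vector. Then $v$ vanishes at $(u_i,u_i)$, so $F_\Lambda$ is singular there. Thus $F_\Lambda\in\cQ$.

Put $F_0=F_{\Lambda_0}$. Equations~\eqref{eq:affine} and~\eqref{eq:pairing} give $F_{\Lambda_q}=F_0+q$. If $F_0$ were in $\Sym^2B$, the discriminant $C_{\Lambda_q}$ would depend only on a point of $\PP(\Sym^2B)=\PP^{14}$. This is impossible, because these curves are dense in $|-2K_S|=\PP^{15}$.
\end{proof}

\subsection{The action of $W(E_6)$}

Let $\sigma$ be the exchange of $x$ and $y$. It acts on $B$, on $\Sym^2B$ and on $\cQ$. By Lemma~\ref{lem:Q}, we have $\sigma F_0=\varepsilon F_0+r$ with $\varepsilon=\pm1$ and $r\in\Sym^2B$. We define a linear automorphism of $V=B^*\oplus B$ by
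\[\tau(\xi,b)=\big(\sigma^*\xi,\ \varepsilon(\sigma b-r\sigma^*\xi)\big)\,.\]
Since $r$ is symmetric, $\tau$ is a similitude with multiplier $\varepsilon$. It sends $\Lambda_q$ to $\Lambda_{q'}$, where $q'=\varepsilon(\sigma q+r)$. In other words,
\begin{equation}\label{eq:swap}
F_0+q'=\varepsilon\,\sigma(F_0+q)\,.
\end{equation}

\begin{lemma}\label{lem:tau}
We have $P\circ\rho\circ\tau=P\circ\rho$, and $\tau\notin\CC^\times H$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be general. By Proposition~\ref{prop:cell} and Equation~\eqref{eq:swap}, the threefolds $Y_\Lambda$ and $Y_{\tau\Lambda}$ are birational. By Lemma~\ref{lem:IJ}, their intermediate Jacobians are $P(\rho(\Lambda))$ and $P(\rho(\tau\Lambda))$. Since $P\circ\rho$ is dominant and $\dim\cM_5<\dim\cA_5$, these are indecomposable and are not Jacobians of curves. They are isomorphic by Theorem~\ref{thm:cg}.

Assume that $\tau\in\CC^\times H$, and let $x$ be general. Then $\tau L_x=L_{x'}$ for a point $x'$ outside the exceptional curves. As $\tau$ acts on $B$ by $\varepsilon\sigma$, Lemma~\ref{lem:B}~(2) gives an equality of planes
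\[\{b\in B~|~b(\cdot,x)=0\}=\{b\in B~|~b(x',\cdot)=0\}\,.\]
Comparing the alternating forms on both sides gives $[x]=[x']$. Every element of this plane then descends to $U/\CC x$ and has four isotropic lines there, so it is alternating. But the alternating forms on $U/\CC x$ make up only a line, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
The subgroup $G$ of $\GSp(V)/\CC^\times$ generated by $H$ and $\tau$ is isomorphic to $W(E_6)$, and $P\circ\rho$ induces $\LG(V)/G\sim\cA_5$. The group $G$ lifts to $\GSp(V)$, and this makes $V$ its irreducible representation of dimension $10$.
\end{theorem}

\begin{proof}
The first statement follows from Propositions~\ref{prop:criterion} and~\ref{prop:R6} and Lemma~\ref{lem:tau}.

The obstruction to lifting $G$ is a class in $H^2(G,\CC^\times)$. It is killed by $2$, because $\GSp(V)/\CC^\times=\mathrm{Sp}(V)/\{\pm1\}$. Its restriction to $H$ is trivial by construction, so it is also killed by the index $27$. Hence it vanishes.

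The $A_i$ are the eigenspaces of $M$. They are permuted transitively by $\fS_5$, and $\fS_4$ acts irreducibly on $A_5$. So $V$ is irreducible under $H$, hence under $G$. Finally, $W(E_6)$ has a single irreducible representation of dimension $10$~\cite{frame}.
\end{proof}

\begin{cor}\label{cor:stable}
The variety $\cA_5\times\PP^4$ is rational.
\end{cor}

\begin{proof}
The group $G$ acts faithfully on $\LG(V)$ and on $\PP(V)$. Let
\[I=\{([v],\Lambda)\in\PP(V)\times\LG(V)~|~v\in\Lambda\}\,.\]
Over $\LG(V)$, this is the projectivization of the tautological bundle of rank $5$. Over $\PP(V)$, it is the Lagrangian Grassmannian of the bundle $v^\perp/\CC v$ of rank $8$. Both bundles are linearized, since $G$ lifts to $\GSp(V)$. By Lemma~\ref{lem:noname},
\[\cA_5\times\PP^4\sim I/G\sim\PP(V)/G\times\PP^{10}\,.\]
Let $\CC^6$ be the reflection representation of $W(E_6)$. The same lemma gives
\[\PP(V)/G\times\PP^6\sim(\PP(V)\times\CC^6)/G\sim\CC^6/G\times\PP^9\,,\]
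and $\CC^6/G$ is an affine space by Chevalley's theorem.
\end{proof}

\begin{rem}
The representation $V$ is classical, as it is the one spanned by Coble's irrational invariants of cubic surfaces~\cite{coble}. Theorem~\ref{thm:main} shows that its Lagrangian Grassmannian is a model of the Galois closure of the Prym map.
\end{rem}

\subsection{Rationality of $\cR_6$}

Unlike $G$, the group $H$ normalizes the product of the five groups $\SL(A_i)$. This lets us dispense with the extra variables.

\begin{theorem}\label{thm:R6}
The variety $\cR_6$ is rational.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:B}~(3), the orbit of $B$ under $\prod\SL(A_i)$ has dimension $15$. It is therefore the dense orbit in $\LG(V)$, and it is $H$-stable. Its quotient $Z$ by $M$ is a torsor under $\prod\PGL(A_i)$. The group $\fS_5$ acts on $Z$, compatibly with its action on $\prod\PGL(A_i)$ by conjugation, and $\cR_6\sim Z/\fS_5$.

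We claim that $\fS_5$ has a fixed point in $Z$. The action of $\fS_4\subset\mathrm{GL}(U)$ on $V$ by change of variables preserves $B$ and multiplies $\omega$ by $\sgn$. It differs from the action of $\fS_4\subset H$ by similitudes lying in $T$, that is, by elements of $\CC^\times M$. So the image of $B$ in $Z$ is fixed by $\fS_4$. Now $Z=\prod Z_i$, where $Z_i$ is the quotient of $Z$ by $\prod_{j\neq i}\PGL(A_j)$, and $\fS_5$ permutes these factors. We have found a point of $Z_5$ fixed by $\fS_4$. Its five translates are the coordinates of a fixed point of $Z$.

Using this point, we identify $Z$ with $\prod\PGL(A_i)$ equivariantly. The map $(X_i)\mapsto([1+X_i])$ from $\bigoplus\mathfrak{sl}(A_i)$ to $\prod\PGL(A_i)$ is birational and equivariant. The representation $\mathfrak{sl}(A_5)$ of $\fS_4$ contains $\sgn$. Hence the induced representation $\bigoplus\mathfrak{sl}(A_i)$ has a direct summand $\sgn\otimes\CC^5$, where $\CC^5$ is the permutation representation. We apply Lemma~\ref{lem:noname} to the projection onto this summand, and then to the tautological line bundle of its projectivization. We obtain
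\[\cR_6\sim\PP(\CC^5)/\fS_5\times\PP^{11}\,,\]
and $\PP(\CC^5)/\fS_5=\PP(1,2,3,4,5)$ is rational.
\end{proof}

\section{Case of genus $5$}\label{sec:five}

A general curve of genus $5$ does not single out a del Pezzo surface, so we work with its net of quadrics. Nodal forms of bidegree $(2,2)$ appear again.

Let $p_1,\dots,p_5$ be the coordinate points of $\PP^4$. Let $\cN$ be the variety of tuples $(t_1,\dots,t_5,[F])$, where the $t_i\in\PP^1$ are distinct and $F$ is a form of bidegree $(2,2)$ on $\PP^1\times\PP^4$ which is singular at the five points $(t_i,p_i)$. If $l_i$ is a linear form vanishing at $t_i$, this means that
\[F(t,x)=\sum_{i,j}a_{ij}\,l_i(t)l_j(t)\,x_ix_j\]
for a symmetric matrix $a$. So $\cN$ is irreducible of dimension $19$. The group $\Gamma=\PGL_2\times(T/\CC^\times\rtimes\fS_5)$, of dimension $7$, acts on it.

For a linear functional $m$ on binary quadratic forms, let $F_m$ be the quadric in $\PP^4$ with matrix $(a_{ij}\,m(l_il_j))$. Let $C_F\subset\PP^4$ be the base locus of these quadrics, and let $\Delta_F\subset\PP^2$ be the quintic $\{\det F_m=0\}$.

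\begin{lemma}\label{lem:smooth}
For general $F$, the quintic $\Delta_F$ is smooth and $C_F$ is a smooth canonical curve of genus $5$.
\end{lemma}

\begin{proof}
Fix the $t_i$, and consider the hypersurface $\{\det F_m=0\}$ in the space $\CC^{15}\times\PP^2$ of pairs $(a,m)$. By generic smoothness, it suffices to show that its singular locus has dimension at most $14$. We sort the points $m$ according to the fifteen lines $m(l_il_j)=0$.

If $m$ lies on none of them, $F_m$ ranges over all symmetric matrices. The singular points then have corank at least $2$, which is a condition of codimension $3$ on $a$.

If $m$ lies on exactly one line, $F_m$ ranges over the symmetric matrices whose $(i,j)$ entry vanishes. At a singular point, the adjugate matrix has rank at most $1$ and is supported on the entries $(i,j)$ and $(j,i)$. So either the corank is at least $2$, or $i=j$ and the $i$-th row vanishes. Both conditions have codimension at least $2$ on $a$.

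There remain finitely many $m$, and we check that $(a,m)$ is not a singular point when $a$ is general. If $m$ is nondegenerate as a bilinear form, at most one entry is forced to vanish in each row and each column, so $\det F_m\neq0$. Otherwise $m$ is the evaluation at some $t_i$. The derivative of the determinant in a direction $m'$ is then $a_{ii}m'(l_i^2)$ times a nonzero minor.

Hence $\Delta_F$ is smooth. If $C_F$ were not a smooth complete intersection at a point $x$, some quadric $F_m$ would be singular at $x$. As $x$ lies on all the quadrics, $\Delta_F$ would be singular at $m$.
\end{proof}

For $x\in C_F$, the vectors $(l_i(t)x_i)_i$ span a subspace of $\CC^5$ which is isotropic for $a$. It is a plane, because $C_F$ contains no coordinate point when the $a_{ii}$ are nonzero. Its Pl\"ucker coordinates are $\det(l_i,l_j)x_ix_j$. The variety of isotropic planes of $a$ is a $\PP^3$, on which the Pl\"ucker coordinates form a basis of $H^0(\cO(2))$. We obtain a morphism $f:C_F\to\PP^3$, and the line bundle $\eta_F=f^*\cO(1)\otimes K_{C_F}^{-1}$ has trivial square.

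\begin{lemma}
For general $F$, the line bundle $\eta_F$ is not trivial.
\end{lemma}

\begin{proof}
Otherwise the coordinates of $f$ span a space $R$ of linear forms on $\PP^4$. Modulo the net, $\Sym^2R$ has the same span as the ten monomials $x_ix_j$ with $i\neq j$. This span has dimension at least $7$, so $\dim R=4$. Now evaluate quadrics at the five coordinate points. The monomials $x_ix_j$ go to $0$, so the image of $\Sym^2R$ lies in that of the net and has dimension at most $3$. But $R$ takes arbitrary values at four of the coordinate points, and so does $\Sym^2R$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:R5}
The map $F\mapsto(C_F,\eta_F)$ induces $\cN/\Gamma\sim\cR_5$.
\end{prop}

\begin{proof}
The evaluations at the points of $\PP^1$ form a smooth conic in the plane of $\Delta_F$. On this conic, $\det F_m$ equals $\det(a)\prod l_i^2$. So the conic cuts out a divisor $2D$ on $\Delta_F$, where $D$ consists of five distinct points. The canonical system of $\Delta_F$ is cut out by conics, and only one conic contains $D$. Hence $\cO(D)$ is a theta characteristic with $h^0=1$, and it determines the conic.

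The curve $C_F$ determines its net of quadrics and $\Delta_F$. Together with the conic, it determines the $\Gamma$-orbit of $(t_1,\dots,t_5,[F])$. Indeed, $F$ is obtained by parametrizing the conic, the $t_i$ are the points of contact, and the $p_i$ are the vertices of the corresponding quadrics. A curve of genus $6$ has $2016$ odd theta characteristics. So, on a dense open set, each fibre of $\cN\dashrightarrow\cM_5$ consists of at most $2016$ orbits.

Since $\dim\cN/\Gamma\geq12$, the map $\cN/\Gamma\dashrightarrow\cM_5$ is dominant, of degree at most $2016$. It factors through $\cR_5\to\cM_5$, which has degree $1023$. As $2016<2\cdot1023$, the map to $\cR_5$ has degree $1$.
\end{proof}

\begin{theorem}\label{thm:R5}
The variety $\cR_5$ is rational.
\end{theorem}

\begin{proof}
We use the kernel of an alternating form of odd size as a covariant, a device familiar from Katsylo's work on nets of quadrics~\cite{katsylo5}. Let $\beta_F$ be the alternating form on $\CC^5$ with matrix $(a_{ij}\det(l_i,l_j))$. It does not depend on the scaling of the $l_i$, and its formation is $\Gamma$-equivariant up to a scalar. For fixed $t_i$, the map $F\mapsto\beta_F$ is linear and surjective onto the alternating forms. So the kernel of a general $\beta_F$ is a point of $\PP^4$ with no zero coordinate.

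A unique element of $T/\CC^\times$ moves this point to $(1:\dots:1)$. Hence $\cN/\Gamma\sim\cN'/(\PGL_2\times\fS_5)$, where $\cN'\subset\cN$ is defined by $(1,\dots,1)\in\ker\beta_F$. These are four independent linear conditions on $F$. Thus $\cN'$ is the projectivization of a bundle of rank $11$ over the space of the $t_i$. This bundle is linearized under $\PGL_2\times\fS_5$, because $F$ has even degree in $t$. It descends to an $\fS_5$-linearized bundle on $\cM_{0,5}$, where $\fS_5$ acts faithfully. By Proposition~\ref{prop:R5} and Lemma~\ref{lem:noname},
\[\cR_5\sim\cM_{0,5}/\fS_5\times\PP^{10}\,.\]
The first factor is a unirational surface, so it is rational.
\end{proof}

\end{document}
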